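\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\d{\partial}
\def\one{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Quasi-stationarity of particle systems and sharp relaxation of the stochastic Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a criterion for the quasi-stationary behavior of absorbed Markov processes whose states are finite patterns of $\Z^d$. It requires no comparison between a return rate and the absorption rate: modulo translations, locality forces the essential decay rate to be at least twice the decay rate. We deduce that every subcritical finite range particle system has a Yaglom limit from every finite configuration, and a unique quasi-stationary distribution if it is irreducible. We then apply the criterion to the backward process of an attractive spin system. For the Glauber dynamics of the Ising model, in any dimension, at all temperatures above the critical one and at all temperatures in a nonzero field, this gives the exact relaxation of the magnetization, Ornstein--Zernike asymptotics for time correlations, an isolated one-particle band and the analyticity of the spectral gap.
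\end{abstract}

\medskip\noindent\textit{Mathematics Subject Classification.} Primary: 60K35, 60J27, 82C20. Secondary: 47D07, 60F99.

\tableofcontents

\section{Introduction}

Let $(Y_t,t\geq0)$ be a Markov chain on $E\cup\{\d\}$, where $E$ is countable and $\d$ is a cemetery point, reached at time $\tau_\d$. A probability measure $\nu$ on $E$ is a \emph{quasi-stationary distribution} if $\P_\nu(Y_t\in\cdot\mid t<\tau_\d)=\nu$ for all $t$. It is the \emph{Yaglom limit} from $\xi$ if $\P_\xi(Y_t\in\cdot\mid t<\tau_\d)$ converges to $\nu$. The name refers to the theorem of~\cite{Yaglom} on subcritical Galton--Watson processes.

The general criteria of Champagnat and Villemonais~\cite{CV}, like the earlier one of Ferrari, Kesten and Mart\'inez~\cite{FKM}, reduce this convergence to a strict inequality between two rates. Surviving outside a well-chosen set must be exponentially less likely than surviving at all. This is the condition $\theta_1<\theta_2$ in Assumption~(E) of~\cite{CV}. For an interacting particle system, neither rate can be computed, and explicit Lyapunov functions usually separate them only when the interaction is weak.

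Our first goal is to show that, for spatially extended systems, this inequality holds automatically. Modulo translations, a finite configuration which lies outside a large finite set has a large diameter. It then contains two distant parts, which evolve almost independently and must both survive. If survival costs $e^{-\lambda_0t}$, survival outside a large finite set should therefore cost $e^{-2\lambda_0t}$, however small $\lambda_0>0$ is. We turn this into a general criterion in Section~\ref{sec:main}.

The first application is Yaglom's theorem for general particle systems. Below, $|\xi|$ is the number of non-empty sites of the configuration $\xi$, and the precise setting is given in Section~\ref{sec:forward}.

\begin{thm}\label{thm:intro-yaglom}
Let $X$ be a translation invariant, finite range particle system on $\Z^d$, with finitely many states per site, for which the empty configuration is absorbing. Let $Y$ be the process $X$ modulo translations. Assume that $X$ is subcritical: there exist $T>0$ and $m<1$ such that
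\begin{equation}\label{eq:subcritical}
\E_\xi|X_T|\leq m|\xi|\quad\text{for all finite configurations }\xi.
\end{equation}
Then, for every finite non-empty $\xi$, there exist $c,\lambda>0$, an integer $j\geq0$ and a quasi-stationary distribution $\nu_\xi$ of $Y$ such that, when $t\to\infty$,
\[
\P_\xi(t<\tau_\d)\sim c\,t^je^{-\lambda t}\quad\text{and}\quad
\left\|\P_\xi(Y_t\in\cdot\mid t<\tau_\d)-\nu_\xi\right\|_{TV}\to0 .
\]
If $Y$ is irreducible, then $j=0$, the convergence is exponential, and $Y$ has exactly one quasi-stationary distribution.
\end{thm}

The closest earlier work is~\cite{FKM}, where $R$-positivity and the Yaglom limit are proved for a class of irreducible discrete time probabilistic automata containing subcritical oriented percolation. For the subcritical contact process, convergence is due to Sturm and Swart~\cite{SS} and to Andjel, Ezanno, Groisman and Rolla~\cite{AEGR}, and uniqueness to Arrejor\'ia, Groisman and Rolla~\cite{AGR}. In Theorem~\ref{thm:intro-yaglom}, subcriticality is the only assumption for convergence. No irreducibility, monotonicity, duality or positivity of death rates is needed.

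Our second goal is to show that the same criterion describes the relaxation of \emph{ergodic} systems. The value of a spin at time $0$ is a random function of the configuration at time $-t$. As $t$ grows, this function is a Markov chain, absorbed when it becomes constant. Its quasi-stationary distribution turns out to be the slowest mode of the dynamics.

Consider the heat-bath Glauber dynamics $(\sigma_t)$ on $\{-1,1\}^{\Z^d}$. At rate $1$, each spin $\sigma(x)$ is resampled, and it is set to $+1$ with probability $\frac12\big(1+\tanh(\beta\sum_{y\sim x}\sigma(y)+h)\big)$. We write $\beta_c$ for the critical inverse temperature.

\begin{thm}\label{thm:intro-ising}
Let $d\geq1$ and $\beta>0$, and assume that $\beta<\beta_c$ or $h\neq0$. Let $\mu$ be the Gibbs measure and $\lambda_0$ the spectral gap of the dynamics in $L^2(\mu)$. There exist $c,c',D,\delta>0$ such that the following holds.
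\begin{itemize}
\item[(i)] Starting from the all-plus configuration,
\[
\E\,\sigma_t(0)-\mu(\sigma(0))=c\,e^{-\lambda_0t}+O\big(e^{-(\lambda_0+\delta)t}\big).
\]
\item[(ii)] For the stationary process, when $t\to\infty$ and uniformly in $x\in\Z^d$,
\[
\Cov(\sigma_0(x),\sigma_t(0))=c'\,t^{-d/2}e^{-\lambda_0t}\left(e^{-|x|^2/(4Dt)}+o(1)\right).
\]
\item[(iii)] For all $k\in[-\pi,\pi]^d$ and $\gamma<2\lambda_0$, the spectrum $\Sigma_k$ at momentum $k$ (defined in Section~\ref{sec:ising}) has finitely many points in $[0,\gamma]$. For $k$ close to $0$, its only point in $[0,\lambda_0+\delta)$ is an analytic function $\lambda(k)=\lambda_0+D|k|^2+O(|k|^3)$.
\item[(iv)] The gap $\lambda_0$ is a real analytic function of $(\beta,h)$.
\item[(v)] If $h=0$, then, for all $\varepsilon\in(0,1)$, the total variation $\varepsilon$-mixing time on $(\Z/n\Z)^d$ is $\frac{d}{2\lambda_0}\log n+O(1)$.
\end{itemize}
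\end{thm}

To our knowledge, results of this precision were available only for the solvable one-dimensional chain~\cite{Glauber} and at sufficiently high temperature, where Minlos~\cite{Minlos} constructed the one-particle subspace by a perturbative expansion. In the whole range of Theorem~\ref{thm:intro-ising}, it was known that relaxation is exponentially fast~\cite{MO,Ott}, and the identification of its rate with the gap goes back to Holley~\cite{Holley}. Lubetzky and Sly~\cite{LS} proved cutoff with a bounded window around an implicitly defined time. Point~(v) combines their theorem with~(i).

Several ideas come from elsewhere. The threshold $2\lambda_0$ is an analogue of the HVZ theorem for many-body Schr\"odinger operators~\cite[Section XIII.5]{RS}. It plays the role of the separation of masses in the Ornstein--Zernike theory of equilibrium correlations~\cite{CIV}. The backward process is the one behind Gray's duality~\cite{Gray}, coupling from the past~\cite{PW} and information percolation~\cite{LS}. The coarse-graining of Section~\ref{sec:proof-analytic} is close to those of~\cite{LS,Ott}. Our contribution is the non-perturbative bound of Theorem~\ref{thm:main} and its consequences. The method says nothing about critical systems or the coexistence line, and $\delta$ is not explicit.

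\bigskip
Section~\ref{sec:main} states the general results. They are applied to systems with an absorbing state in Section~\ref{sec:forward} and to ergodic spin systems in Section~\ref{sec:backward}. They are proved in Sections~\ref{sec:proof} and~\ref{sec:proof-other}, and analyticity is proved in Section~\ref{sec:proof-analytic}. The letters $C$ and $c$ denote positive finite constants which may change from line to line.

\section{Main results}\label{sec:main}

We write $\|x\|$ for the supremum norm on $\Z^d$, and we use it for all distances. A \emph{space of patterns} is a countable set $\cE$ with an action $\xi\mapsto\xi+x$ of $\Z^d$, in which each $\xi$ has a finite non-empty support $\supp\xi\subset\Z^d$. We require that $\supp(\xi+x)=\supp\xi+x$ and that only finitely many patterns have a given support. The cardinality and the diameter of $\supp\xi$ are denoted by $|\xi|$ and $\diam\xi$, and both are $0$ for $\d$. Let $z(\xi)$ be the first site of $\supp\xi$ in lexicographic order, and let $E=\{\xi\in\cE:z(\xi)=0\}$. Subsets of $E$ on which the diameter is bounded are finite.

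Let $X$ be a non-explosive continuous time Markov chain on $\cE\cup\{\d\}$, absorbed at $\d$, with translation invariant rates. For $t<\tau_\d$, we define the \emph{position} $Z_t=z(X_t)$ and the \emph{shape} $Y_t=X_t-Z_t$, and we set $Y_t=\d$ afterwards. Then $Y$ is a Markov chain on $E\cup\{\d\}$. For $k\in\R^d$, the formula
\[
P^k_tg(\xi)=\E_\xi\left[e^{ik\cdot Z_t}g(Y_t);\,t<\tau_\d\right],\quad\xi\in E,
\]
defines a semigroup, and $P_t:=P^0_t$ is the sub-Markovian semigroup of $Y$. We define
\begin{equation}\label{eq:lambda0}
\lambda_0=\sup\left\{\lambda\geq0:\ \exists C,\ \forall\xi\in\cE,\ \forall t\geq0,\ \P_\xi(t<\tau_\d)\leq C|\xi|^Ce^{-\lambda t}\right\}.
\end{equation}
Finally, $R_t$ denotes the largest distance from $\supp X_0$ to a site of $\bigcup_{s\leq t}\supp X_s$.

\medskip\noindent\textbf{Assumption (S).}
\begin{itemize}
\item[(S1)] \textit{(Finite speed).} There exists $c_1\geq1$ such that the total jump rate out of $\xi$ is at most $c_1|\xi|$, and
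\[
\P_\xi(R_t>r)\leq c_1|\xi|\,e^{c_1t-r},\quad\forall\xi\in\cE,\ \forall t,r\geq0.
\]
\item[(S2)] \textit{(Sub-criticality).} $\lambda_0>0$.
\item[(S3)] \textit{(Distant survivors).} For all $\gamma<2\lambda_0$, there exists $C$ such that
\[
\P_\xi(\diam X_t>Ct)\leq C|\xi|^Ce^{-\gamma t},\quad\forall\xi\in\cE,\ \forall t\geq1.
\]
\end{itemize}

Note that (S1) implies $\P_\xi(t<\tau_\d)\geq e^{-c_1|\xi|t}$, so that $\lambda_0<\infty$. In our applications, (S1) and (S3) follow from locality alone, without any knowledge of $\lambda_0$.

For $\varphi\geq1$, let $L^\infty(\varphi)$ be the Banach space of complex functions $f$ on $E$ with norm $\sup|f|/\varphi<\infty$. Our main result says that the spectrum is discrete up to $2\lambda_0$. It is proved in Section~\ref{sec:proof}.

\begin{thm}\label{thm:main}
Assume (S), and fix $q\geq0$ and $\gamma\in(\lambda_0,2\lambda_0)$. There exists a function $\varphi$ on $E$, with $|\xi|^q\leq\varphi(\xi)\leq C|\xi|^C$, which has the following property. For all $k\in\R^d$, the operators $P_t^k$ are bounded on $L^\infty(\varphi)$, and there exist a finite rank projection $\Pi_k$ commuting with them and an operator $G_k$ on the range of $\Pi_k$ such that
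\begin{equation}\label{eq:main}
\left\|P^k_t-e^{-tG_k}\Pi_k\right\|\leq C_k\,e^{-\gamma t},\quad\forall t\geq0.
\end{equation}
The eigenvalues of $G_k$ have real parts in $[\lambda_0,\gamma]$. Moreover, $\lambda_0$ is an eigenvalue of $G_0$, and it is the only one with real part $\lambda_0$.
\end{thm}

\begin{rem}
The factor $2$ is optimal. Consider at most two motionless particles, which die independently at rate $1$. Then $\lambda_0=1$, and the indicator of each two-particle shape is an eigenfunction of $P_t$ for the eigenvalue $e^{-2t}$.
\end{rem}

The other results of this section are proved in Section~\ref{sec:proof-other}. Some of them use the following condition, which is satisfied when $Y$ is irreducible.

\medskip\noindent\textbf{Assumption (I).} There exists $o\in E$ which is accessible for $Y$ from every state of $E$, and such that $\sup_t\P_\xi(t<\tau_\d)/\P_o(t<\tau_\d)<\infty$ for all $\xi\in E$.

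\begin{thm}\label{thm:yaglom}
Assume (S).
\begin{itemize}
\item[(i)] If every state of $E$ is accessible from $\xi$, then $\P_\xi(t<\tau_\d)\sim c\,t^je^{-\lambda_0t}$ for some $c>0$ and some integer $j\geq0$. Moreover, $\P_\xi(Y_t\in\cdot\mid t<\tau_\d)$ converges in total variation to a quasi-stationary distribution.
\item[(ii)] Assume also (I). Then there exist a quasi-stationary distribution $\nu_{QSD}$, under which $|\xi|$ has moments of all orders, and a positive function $\eta$ on $E$ with the following property. For all $q\geq0$, there exist $C,\delta>0$ such that
\begin{equation}\label{eq:expo}
\left|e^{\lambda_0t}P_tg(\xi)-\eta(\xi)\,\nu_{QSD}(g)\right|\leq C|\xi|^Ce^{-\delta t}
\end{equation}
for all $\xi\in E$, $t\geq0$ and $|g|\leq|\cdot|^q$. In particular, for all initial laws $\pi$ with $\pi(|\cdot|^C)<\infty$,
\[
\left\|\P_\pi(Y_t\in\cdot\mid t<\tau_\d)-\nu_{QSD}\right\|_{TV}\leq 2C\,e^{-\delta t}\,\frac{\pi(|\cdot|^C)}{\pi(\eta)}.
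\]
\end{itemize}
\end{thm}

Under (I), we have $\nu_{QSD}(o)>0$ since $o$ is accessible. We set $N_o=\min\{n\geq1:Y_n=o\}$, where $n$ runs over the integers.

\begin{prop}\label{prop:return}
Assume (S) and (I). Then $\E_o[e^{\lambda_0N_o};N_o<\infty]=1$, and there exist $C,\delta>0$ such that
\[
\P_\xi(n<N_o\wedge\tau_\d)\leq C|\xi|^Ce^{-(\lambda_0+\delta)n},\quad\forall\xi\in E,\ \forall n\geq0.
\]
\end{prop}

The last result describes the position. By Fourier inversion, it gives a local limit theorem for $Z_t$ conditionally on survival.

\begin{thm}\label{thm:band}
Assume (S) and (I), and that every translate of $o$ is accessible from $o$ for $X$. Fix $q\geq0$. There exist $\delta>0$, a ball $U$ centered at $0$ and an analytic function $\lambda:U\to\mathbb C$ such that
\[
\lambda(k)=\lambda_0-iv\cdot k+\tfrac12\,k\cdot\Gamma k+O(|k|^3),\qquad\operatorname{Re}\lambda(k)\geq\lambda_0+c|k|^2,
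\]
with $v\in\R^d$ and $\Gamma$ real and positive definite, and such that, for all $\xi\in E$,
\begin{equation}\label{eq:band}
P^k_tg(\xi)=\one_U(k)\,\alpha(t,k)\,e^{-\lambda(k)t}+O\big(e^{-(\lambda_0+\delta)t}\big).
\end{equation}
Here $\alpha(t,k)=\eta(\xi)\nu_{QSD}(g)+O(|k|)$ is $1$-periodic in $t$. The error terms are uniform in $t\geq0$, $k\in[-\pi,\pi]^d$ and $|g|\leq|\cdot|^q$.
\end{thm}

\section{Application to particle systems with an absorbing state}\label{sec:forward}

\subsection{Graphical construction}\label{sec:graphical}

Let $\Lambda(x,r)=\{y:\|y-x\|\leq r\}$. Fix a finite set $\mathbb A$, an integer $\rho\geq1$ and $W=\Lambda(0,\rho)$. Let $\Psi$ be a finite set of maps $\psi:\mathbb A^W\to\mathbb A^W$, with rates $w_\psi>0$. To each pair $(x,\psi)$ we attach an independent Poisson process on $\R$ with rate $w_\psi$. At each of its points, $\psi$ is applied to the configuration in the \emph{window} $x+W$. Every translation invariant finite range particle system is of this form, with one map for each local transition. We denote by $\Phi_{s,t}:\mathbb A^{\Z^d}\to\mathbb A^{\Z^d}$ the resulting random flow. We denote by $\Phi^{x,r}_{s,t}$ the flow which only uses the windows contained in $\Lambda(x,r)$.

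A \emph{chain} is a sequence of Poisson points with increasing times, or with decreasing times, in which consecutive windows intersect. For a time interval $J$ of length $t$, let $\cL(x,r,J)$ be the event that some chain in $J$ has a first window containing $x$ and a last window not contained in $\Lambda(x,r)$. Such a chain has more than $r/(2\rho)$ points. The expected number of chains with $n$ points starting at $x$ is at most $2(\kappa_0t)^n/n!$, where $\kappa_0=(4\rho+1)^d\sum_\psi w_\psi$. Setting $\kappa=e^{2\rho}\kappa_0$, we obtain
\begin{equation}\label{eq:chain}
\P(\cL(x,r,J))\leq2\sum_{n\geq0}e^{2\rho n-r}\frac{(\kappa_0t)^n}{n!}=2e^{\kappa t-r}.
\end{equation}
Stopping the chain at its first exit shows that $\cL(x,r,J)$ only depends on the windows contained in $\Lambda(x,r+2\rho)$. In addition,
\begin{equation}\label{eq:local}
\text{outside }\cL(x,r,[s,t]),\quad\Phi_{s,t}(\omega)(x)=\Phi^{x,r}_{s,t}(\omega)(x)\quad\text{for all }\omega.
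\end{equation}

\subsection{Subcritical systems}

We assume in the rest of this section that $\mathbb A$ contains an empty state $0$ and that every $\psi$ fixes the empty window. Patterns are the configurations with a finite, nonzero number of non-empty sites, $\d$ is the empty configuration, and $X_t=\Phi_{0,t}(X_0)$.

\begin{lem}\label{lem:equiv}
Condition~\eqref{eq:subcritical} is equivalent to each of the following:
\begin{itemize}
\item[(a)] $\P_\xi(t<\tau_\d)\leq C|\xi|^Ce^{-ct}$ for all finite $\xi$ and all $t\geq0$;
\item[(b)] $\sup_\omega\P(\Phi_{0,t}(\omega)(0)\neq0)\leq Ce^{-ct}$ for all $t\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
Condition~\eqref{eq:subcritical} gives $\P_\xi(nT<\tau_\d)\leq m^n|\xi|$, hence~(a). Let $r=\lceil(\kappa+1)t\rceil$. By~\eqref{eq:chain} and~\eqref{eq:local}, replacing $\omega$ by its restriction to $\Lambda(0,r)$ changes the probability in~(b) by at most $2e^{-t}$. So (a) implies~(b). Finally, (b) and~\eqref{eq:chain} give
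\[
\E_\xi|X_t|\leq C|\xi|\Big((2r+1)^de^{-ct}+\sum_{\|y\|>r}e^{\kappa t-\|y\|}\Big),
\]
which is less than $|\xi|/2$ for large $t$.
\end{proof}

For the contact process, these conditions hold in the whole subcritical phase~\cite{BG}. They also hold for every system whose set of non-empty sites is dominated by a subcritical contact process, whatever the types and their interactions.

\begin{prop}\label{prop:forward}
Assume~\eqref{eq:subcritical}. Let $\cE$ be a non-empty translation invariant set of patterns which $X$ can only leave by absorption. Then (S) holds on $\cE$.
\end{prop}

\begin{proof}
Only the Poisson points whose window meets the support produce jumps, and every new site is linked to $\supp X_0$ by a chain. So (S1) follows from~\eqref{eq:chain}. Lemma~\ref{lem:equiv} gives (S2).

To prove (S3), fix $\xi$, $t$ and $r$, and let $\Lambda$ be the set of sites within distance $r$ of $\supp\xi$. Define
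\begin{equation}\label{eq:Aprime}
A'=\left\{x\in\Lambda:\Phi^{x,r}_{0,t}(\xi)(x)\neq0\right\}.
\end{equation}
Outside $\bigcup_{x\in\Lambda}\cL(x,r,[0,t])$, we have $\supp X_t=A'$. The traces of $A'$ on sets at mutual distances larger than $2r$ are independent. Moreover, $\P(x\in A')\leq\P_\xi(t<\tau_\d)+2e^{\kappa t-r}$. Therefore
\[
\P_\xi(\diam X_t>2r)\leq2|\Lambda|e^{\kappa t-r}+|\Lambda|^2\left(\P_\xi(t<\tau_\d)+2e^{\kappa t-r}\right)^2 .
\]
We take $r=\lceil(\kappa+2\lambda_0)t\rceil$, so that $|\Lambda|\leq C|\xi|t^d$ for $t\geq1$. Then (S3) follows from~\eqref{eq:lambda0}.
\end{proof}

Uniqueness comes from the next result, which needs no irreducibility.

\begin{prop}\label{prop:tails}
Assume~\eqref{eq:subcritical}. Every quasi-stationary distribution $\nu$ of $Y$ satisfies $\nu(\diam>n)\leq Ce^{-cn}$ for all $n\geq0$.
\end{prop}

\begin{proof}
Let $\lambda<\infty$ be such that $\nu P_t=e^{-\lambda t}\nu$, and set $M=\lambda+1$. Let $c_0$ be the exponent in Lemma~\ref{lem:equiv}(b), and let $D=\lfloor e^{c_0t/(4d)}\rfloor$. We claim that there exists $b'$ such that, with $r=\lceil b't\rceil$, for all large $t$ and all $\xi$,
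\begin{equation}\label{eq:claim}
\P_\xi(2r<\diam X_t\leq D)\leq Ce^{-c_0t/2}\,\P_\xi(t<\tau_\d)+Ce^{-Mt}.
\end{equation}

\medskip\noindent\textit{Step 1. Large configurations.} Let $b=\kappa+2+c_0$ and assume that $|\xi|>e^{bt}$. For large $t$, $\supp\xi$ contains $n=\lceil e^{(\kappa+1)t}\rceil$ sites at mutual distances larger than $D$. Independently of the others, each of them is covered by no window during $[0,t]$ with probability at least $e^{-\kappa t}$. If $\diam X_t\leq D$, this happens to at most one of them. The left-hand side of~\eqref{eq:claim} is thus at most $n(1-e^{-\kappa t})^{n-1}\leq e^{-Mt}$.

\medskip\noindent\textit{Step 2. Other configurations.} Assume that $|\xi|\leq e^{bt}$, and define $A'$ by~\eqref{eq:Aprime}. If $b'$ is large enough, then $\P(A'\neq\supp X_t)\leq e^{-Mt}$ and $\P(y\in A')\leq Ce^{-c_0t}$ for all $y$. If $2r<\diam A'\leq D$, there exist $x,y\in A'$ such that $2r<\|x-y\|\leq D$ and $A'\subset\Lambda(x,D+2r)$. For such $x$ and $y$, the events $\{x\in A'\}$, $\{y\in A'\}$ and $\{A'\subset\Lambda(x,D+2r)\}$ are independent. Since $2r\leq D$ for large $t$,
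\begin{align*}
\P(2r<\diam A'\leq D)&\leq CD^de^{-c_0t}\sum_x\P\big(x\in A',\ A'\subset\Lambda(x,2D)\big)\\
&\leq CD^{2d}e^{-c_0t}\,\P(A'\neq\emptyset).
\end{align*}
This proves~\eqref{eq:claim}.

\medskip\noindent\textit{Step 3. Conclusion.} We integrate~\eqref{eq:claim} with respect to $\nu$ and divide by $e^{-\lambda t}$. This gives $\nu(2r<\diam\leq D)\leq Ce^{-ct}$. For $t_0$ large, the intervals $(2r,D]$ corresponding to $t=t_0,t_0+1,\ldots$ cover $(2\lceil b't_0\rceil,\infty)$. Summing over them ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-yaglom}]
Apply Proposition~\ref{prop:forward} and Theorem~\ref{thm:yaglom}(i) to the set $\cE$ of translates of the patterns accessible from $\xi$. This gives the first part.

If $Y$ is irreducible, Theorem~\ref{thm:yaglom}(ii) applies. Since $|\xi|\leq(1+\diam\xi)^d$, Proposition~\ref{prop:tails} shows that every quasi-stationary distribution $\nu$ has moments of all orders. Hence $\nu=\P_\nu(Y_t\in\cdot\mid t<\tau_\d)$ converges to $\nu_{QSD}$, and $\nu=\nu_{QSD}$. The same argument applies on any set $\cE$ as in Proposition~\ref{prop:forward} on which (I) holds.
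\end{proof}

\begin{rem}
The factor $t^j$ does occur. A particle which passes through two successive types, each with an exponential lifetime of mean $1$, survives with probability $(1+t)e^{-t}$. Also, an exponential tail of $\tau_\d$ from each fixed configuration cannot replace~\eqref{eq:subcritical}. In the one-dimensional biased voter model started from an interval, the length is a random walk with negative drift. Its survival probability has a factor $t^{-3/2}$, and it has a continuum of quasi-stationary distributions (see~\cite{Pollett} for recent results on them).
\end{rem}

\section{Application to ergodic spin systems}\label{sec:backward}

\subsection{Attractive systems}

We now take $\mathbb A=\{0,1\}$ in the construction of Section~\ref{sec:graphical}. We assume that all the maps $\psi$ are increasing, and that $\Psi$ contains the two \emph{resets}, which set the central site to $0$ and to $1$ respectively. Every attractive finite range spin-flip system with positive rates can be represented in this way. Let $(S_t)$ be the semigroup of the system, let $\underline0$ and $\underline1$ be the constant configurations, and let
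\[
\Delta(t)=\P\big(\Phi_{0,t}(\underline1)(0)\neq\Phi_{0,t}(\underline0)(0)\big).
\]
We call the system \emph{exponentially ergodic} if $\Delta(t)\leq Ce^{-ct}$. It then has a unique invariant measure $\mu$, which is translation invariant.

\begin{thm}\label{thm:attractive}
Assume that the system is exponentially ergodic. There exist $\lambda_0,\delta>0$ such that, for all local functions $f$ and all translation invariant initial laws $\pi$,
\[
\pi(S_tf)=\mu(f)+a(f)\,b(\pi)\,e^{-\lambda_0t}+O\big(e^{-(\lambda_0+\delta)t}\big).
\]
The linear functional $a$ is positive on non-constant increasing functions, and $b(\delta_{\underline1})>0$.
\end{thm}

\begin{thm}\label{thm:analytic}
The set of rates $w\in(0,\infty)^\Psi$ for which the system is exponentially ergodic is open, and $\lambda_0$ is real analytic on this set.
\end{thm}

Theorem~\ref{thm:analytic} is proved in Section~\ref{sec:proof-analytic}. Both results rely on the backward process, which we now define. Let $\cE$ be the set of non-constant increasing local functions $\xi:\{0,1\}^{\Z^d}\to\{0,1\}$. The support of $\xi$ is the set of sites on which it depends. Starting from $\xi$, we set $X_t=\xi\circ\Phi_{-t,0}$ if this function is not constant, and $X_t=\d$ otherwise. This is a Markov chain: at rate $w_\psi$, the current function is composed with the map $\psi$ acting on $x+W$. Let $o\in E$ be the function $\omega\mapsto\omega(0)$.

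\begin{lem}\label{lem:backward}
If the system is exponentially ergodic, then $X$ satisfies (S) and (I).
\end{lem}

\begin{proof}
Condition (S1) follows from~\eqref{eq:chain} as before. For $s\leq s'$, let $H_{s,s'}(x)$ be the support of $\omega\mapsto\Phi_{-s',-s}(\omega)(x)$, which is empty if this function is constant. By monotonicity, $\P(H_{0,t}(x)\neq\emptyset)=\P_o(t<\tau_\d)=\Delta(t)$. Moreover,
\begin{equation}\label{eq:additive}
\supp X_{s'}\subset\bigcup_{x\in\supp X_s}H_{s,s'}(x).
\end{equation}
Hence $\P_\xi(t<\tau_\d)\leq|\xi|\,\P_o(t<\tau_\d)$, which gives (S2) and the second part of~(I). Any $\xi\in\cE$ becomes a translate of $o$ when all its variables but one are reset to suitable values. So $o$ is accessible.

Outside $\bigcup_{x\in\supp\xi}\cL(x,r,[-t,0])$, each set $H_{0,t}(x)$ with $x\in\supp\xi$ is contained in $\Lambda(x,r)$ and can be computed from $\Phi^{x,r}_{-t,0}$. If in addition $\diam X_t>4r$, two of these sets, attached to sites at distance larger than $2r$, are non-empty. By independence of the two localized flows,
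\[
\P_\xi(\diam X_t>4r)\leq2|\xi|e^{\kappa t-r}+|\xi|^2\left(\P_o(t<\tau_\d)+2e^{\kappa t-r}\right)^2.
\]
Taking $r=\lceil(\kappa+2\lambda_0)t\rceil$ gives (S3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attractive}]
For $\xi\in\cE$, we have $S_t\xi(\omega)=\E[\xi\circ\Phi_{-t,0}(\omega)]$ and $\mu(\xi)=\E[\mu(\xi\circ\Phi_{-t,0})]$. Constant functions do not contribute to the difference, so
\begin{equation}\label{eq:duality}
S_t\xi(\omega)-\mu(\xi)=\E_\xi\left[X_t(\omega)-\mu(X_t);\,t<\tau_\d\right].
\end{equation}
For $\xi\in E$, this gives $\pi(S_t\xi)-\mu(\xi)=P_tg(\xi)$, where $g(\zeta)=\pi(\zeta)-\mu(\zeta)$. Then~\eqref{eq:expo} gives the result for $\xi$, with $a(\xi)=\eta(\xi)$ and $b(\pi)=\nu_{QSD}(g)$.

Up to an additive constant, every local function $f$ is a linear combination of elements of $\cE$, with positive coefficients if $f$ is increasing. The result follows, with $a(f)=\lim e^{\lambda_0t}(S_tf(\underline1)-S_tf(\underline0))$. Finally, $b(\delta_{\underline1})\geq\nu_{QSD}(o)(1-\mu(o))>0$.
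\end{proof}

We will also need a bound on correlations. Let $f_x$ be the translate of $f$ by $x$.

\begin{lem}\label{lem:cov}
If the system is exponentially ergodic, then, for all local $f$ and all $\zeta\in\cE$, we have $\sum_x|\Cov_\mu(f_x,\zeta)|\leq C_f|\zeta|^2$.
\end{lem}

\begin{proof}
Assume that the supports of $f_x$ and $\zeta$ are at distance larger than $2r$, and let $t=r/(2\kappa)$. If $\omega$ has law $\mu$ and is independent of the flow, then $\Phi_{-t,0}(\omega)$ has law $\mu$. Its value at any site $y$ equals $\Phi^{y,r}_{-t,0}(\underline1)(y)$, except with probability $\Delta(t)+2e^{-r/2}$. The latter variables form independent families on the two supports. Hence $|\Cov_\mu(f_x,\zeta)|\leq C_f|\zeta|e^{-cr}$, and it remains to sum over $x$.
\end{proof}

\subsection{The stochastic Ising model}\label{sec:ising}

We identify $\sigma$ with $\omega=(1+\sigma)/2$. Let $p_j$ be the probability that a resampled spin with $j$ plus neighbors is set to $+1$, with the conventions $p_{-1}=0$ and $p_{2d+1}=1$. For $0\leq j\leq2d+1$, let $\psi_j$ set the central site to $1$ if it has at least $j$ neighbors equal to $1$, and to $0$ otherwise. The heat-bath dynamics corresponds to the rates $w_j=p_j-p_{j-1}$. These are positive and analytic in $(\beta,h)$ for $\beta>0$. The maps $\psi_0$ and $\psi_{2d+1}$ are the two resets.

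We use two known results. First, if $\beta<\beta_c$ or $h\neq0$, the Ising model has the weak mixing property: the influence of the boundary condition on a set of spins decays exponentially with its distance to the boundary (see~\cite{Ott}, and~\cite{ABF} for the sharpness of the phase transition). Second, for attractive Glauber dynamics, weak mixing implies that $\Delta(t)$ decays exponentially~\cite{MO}. So the system is exponentially ergodic.

For a real local function $f$, we set
\[
\widehat C^f_t(k)=\sum_xe^{ik\cdot x}\Cov_\mu(f_x,S_tf).
\]
This is the limit over large cubes $\Lambda$ of $|\Lambda|^{-1}\langle F,S_tF\rangle_{L^2(\mu)}$, where $F=\sum_{x\in\Lambda}e^{ik\cdot x}(f_x-\mu(f))$. By reversibility, it is therefore of the form $\int e^{-ut}\varrho_{f,k}(du)$, for a finite positive measure $\varrho_{f,k}$ on $\R_+$. The \emph{spectrum at momentum $k$} is the union $\Sigma_k$ of the supports of these measures, over all local $f$.

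\begin{proof}[Proof of Theorem~\ref{thm:intro-ising}]
Let $\lambda_0$ be the decay rate of the backward process. We identify it with the gap in Step~2. Points~(i) and~(iv) then follow from Theorems~\ref{thm:attractive} and~\ref{thm:analytic}. The map $\psi_1$ turns $o$ into the maximum of the neighbors of $0$, and resets turn this maximum into any one of these neighbors. So Theorem~\ref{thm:band} applies.

\medskip\noindent\textit{Step 1. Proof of (ii).} Define $b^f_k(\zeta)=\sum_xe^{ik\cdot x}\Cov_\mu(f_x,\zeta)$. By Lemma~\ref{lem:cov}, $|b_k^f(\zeta)|\leq C_f|\zeta|^2$, and $\nu_{QSD}(b^f_k)$ is continuous in $k$. By~\eqref{eq:duality} and translation invariance,
\begin{equation}\label{eq:fourier}
\sum_xe^{ik\cdot x}\Cov_\mu(f_x,S_t\xi)=P^k_tb^f_k(\xi),\quad\forall\xi\in E.
\end{equation}
Take $f=\xi=o$. By the FKG inequality, $b^o_0\geq0$ and $b^o_0(o)\geq\operatorname{Var}_\mu(o)>0$. Hence $c_2:=\eta(o)\nu_{QSD}(b^o_0)$ is positive. We insert~\eqref{eq:band} into the Fourier inversion formula and replace $k$ by $k/\sqrt t$. By dominated convergence, uniformly in $x$,
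\[
\Cov_\mu(o_x,S_to)=\frac{c_2\,e^{-\lambda_0t}}{\sqrt{(2\pi t)^d\det\Gamma}}\left(e^{-(x-vt)\cdot\Gamma^{-1}(x-vt)/(2t)}+o(1)\right).
\]
The left-hand side is invariant under the lattice symmetries fixing $0$. So $v=0$ and $\Gamma=2D\,\mathrm{Id}$ for some $D>0$.

\medskip\noindent\textit{Step 2. The gap.} By~\eqref{eq:duality}, $\|S_tf-\mu(f)\|_\infty\leq C_fe^{-\lambda_0t}$ for all local $f$. These functions are dense in $L^2(\mu)$, so the gap is at least $\lambda_0$ by the spectral theorem. By~(ii) with $x=0$, it is at most $\lambda_0$.

\medskip\noindent\textit{Step 3. Proof of (iii).} For $|s|<1$,
\begin{equation}\label{eq:stieltjes}
\sum_{n\geq0}s^n\,\widehat C^f_n(k)=\int\frac{\varrho_{f,k}(du)}{1-se^{-u}}.
\end{equation}
By linearity, $\widehat C^f_n(k)$ is a finite linear combination of terms of the form~\eqref{eq:fourier}. Apply Theorem~\ref{thm:main} with $q=2$. The left-hand side of~\eqref{eq:stieltjes} extends meromorphically to $\{|s|<e^\gamma\}$, and its poles lie in a finite set which does not depend on $f$. By Stieltjes inversion, $\supp\varrho_{f,k}\cap[0,\gamma)$ is the set of $u$ such that $e^u$ is a pole. This proves the first assertion, since $\gamma<2\lambda_0$ is arbitrary.

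For $k\in U$, \eqref{eq:band} shows that the only possible pole in $\{|s|<e^{\lambda_0+\delta}\}$ is $e^{\lambda(k)}$. For $f=o$ and $k$ small it is indeed a pole, because $c_2>0$. The right-hand side of~\eqref{eq:stieltjes} is holomorphic outside $[1,\infty)$, so $\lambda(k)$ is real. The second assertion follows.

\medskip\noindent\textit{Step 4. Proof of (v).} For $h=0$ and $\beta<\beta_c$, \cite[Theorem~1]{LS} states that the $\varepsilon$-mixing time on $(\Z/n\Z)^d$ is $t_n+O(1)$. Here $t_n$ is the first time at which the mean spin at a site, starting from all plus, is at most $n^{-d/2}$. By~\eqref{eq:chain} and~\eqref{eq:local}, this mean differs from its value on $\Z^d$ by at most $Ce^{\kappa t-n/3}$. So (i) gives $t_n=\frac d{2\lambda_0}\log n+O(1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Preliminary estimates}

By (S1), $R_t$ is stochastically dominated by $\log(c_1|\xi|)+c_1t$ plus a standard exponential variable. Since $|X_s|\leq|\xi|(2R_t+1)^d$ for $s\leq t$, we obtain, for all $p\geq1$ and $0\leq\varepsilon\leq1/2$,
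\begin{equation}\label{eq:moments}
\E_\xi\Big[\sup_{s\leq t}|X_s|^p\Big]^{1/p}\leq C_p|\xi|(1+t+\log|\xi|)^d,\qquad\E_\xi e^{\varepsilon R_t}\leq2\big(c_1|\xi|e^{c_1t}\big)^\varepsilon.
\end{equation}
H\"older's inequality then gives the following fact. If events $\Omega_t$ satisfy $\P_\xi(\Omega_t)\leq C|\xi|^Ce^{-\gamma t}$, then, for all $q\geq0$ and $\gamma'<\gamma$, there exists $C'$ such that
\begin{equation}\label{eq:holder}
\E_\xi\left[|X_t|^q;\Omega_t\right]\leq C'|\xi|^{C'}e^{-\gamma't}.
\end{equation}

\subsection{Return to a finite set}

The next proposition is the key step. We observe the process after a time proportional to the logarithm of its size. This time is long enough to absorb the polynomial factor in (S3). It is also short enough to be paid for by the decrease of the size.

For $K\subset E$, let $T_K=\inf\{t\geq0:Y_t\in K\}$.

\begin{prop}\label{prop:key}
Assume (S). For all $\gamma\in(0,2\lambda_0)$, there exist a finite set $K\subset E$ and $C$ such that $\E_\xi e^{\gamma(T_K\wedge\tau_\d)}\leq C|\xi|^C$ for all $\xi\in E$.
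\end{prop}

\begin{proof}
Fix $\varepsilon>0$ such that $\gamma':=\gamma+3\varepsilon<2\lambda_0$, and let $C_0\geq1$ be the constant of (S3) for $\gamma'$. Define $u>1$ by $\gamma'(1-1/u)=\gamma+2\varepsilon$. Choose $a\geq\max(1,C_0/\varepsilon)$, and then $p>\max(1,\gamma a)$. We set
\[
n(\xi)=n_0+\lceil a\log|\xi|\rceil,
\]
for an integer $n_0\geq1$ to be chosen. We claim that, for suitable $n_0$ and $K$,
\begin{equation}\label{eq:drift}
e^{\gamma n(\xi)}\,\E_\xi\left[|Y_{n(\xi)}|^p;\ Y_{n(\xi)}\notin K\right]\leq\tfrac12|\xi|^p,\quad\forall\xi\in E.
\end{equation}
We write $n$ for $n(\xi)$ and split the expectation according to the diameter.

\medskip\noindent\textit{Step 1. Large diameter.} We have $|\xi|^{C_0}\leq e^{\varepsilon n}$ and $\log|\xi|\leq n$. By H\"older's inequality, \eqref{eq:moments} and (S3),
\begin{align*}
e^{\gamma n}\,\E_\xi\left[|Y_n|^p;\ \diam Y_n>C_0n\right]
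&\leq e^{\gamma n}\,C|\xi|^pn^{dp}\left(C_0|\xi|^{C_0}e^{-\gamma'n}\right)^{1-1/u}\\
&\leq C|\xi|^pn^{dp}e^{-\varepsilon n},
\end{align*}
where $C$ does not depend on $n_0$. We fix $n_0$ so large that this is at most $|\xi|^p/4$.

\medskip\noindent\textit{Step 2. Small diameter.} The event $\{\diam Y_n\leq C_0n\}$ contributes at most $e^{\gamma n}(C_0n+1)^{dp}$. Since $p>\gamma a$, there exists $M$ such that this is at most $|\xi|^p/4$ when $|\xi|>M$. We define the finite set
\[
K=\left\{\zeta\in E:\ \diam\zeta\leq C_0\big(n_0+\lceil a\log M\rceil\big)\right\}.
\]
When $|\xi|\leq M$, the event $\{\diam Y_n\leq C_0n\}$ implies $Y_n\in K\cup\{\d\}$, so it contributes nothing. This proves~\eqref{eq:drift}.

\medskip\noindent\textit{Step 3. Iteration.} Define $s_0=0$ and $s_{j+1}=s_j+n(Y_{s_j})$, up to the first index $J\geq1$ such that $Y_{s_J}\in K\cup\{\d\}$. By~\eqref{eq:drift} and the strong Markov property, $\E_\xi[e^{\gamma s_j}|Y_{s_j}|^p;j<J]\leq2^{-j}|\xi|^p$. In particular, $J<\infty$ almost surely. Since $e^{\gamma n(\zeta)}\leq C|\zeta|^p$ for all $\zeta\in E$,
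\[
\E_\xi e^{\gamma s_J}\leq\sum_{j\geq0}\E_\xi\left[e^{\gamma s_{j+1}};\,j<J\right]\leq2C|\xi|^p.
\]
As $T_K\wedge\tau_\d\leq s_J$, the proof is complete.
\end{proof}

\subsection{Quasi-compactness}

Fix $\gamma<\gamma_1<\gamma_2<2\lambda_0$, and let $K$ be given by Proposition~\ref{prop:key} for $\gamma_2$. Let $Q_tf(\xi)=\E_\xi[f(Y_t);t<T_K\wedge\tau_\d]$. We set $\varphi(\xi)=|\xi|^q$ for $\xi\in K$, and
\[
\varphi(\xi)=c_1\int_0^\infty e^{\gamma_1t}\,Q_t\big(|\cdot|^{q+1}\big)(\xi)\,dt,\quad\forall\xi\in E\setminus K.
\]
By~\eqref{eq:holder}, $\varphi(\xi)\leq C|\xi|^C$. The chain stays at $\xi$ until time $t$ with probability at least $e^{-c_1|\xi|t}$, so $\varphi(\xi)\geq|\xi|^q$. The semigroup property gives $Q_t\varphi\leq e^{-\gamma_1t}\varphi$.

By the strong Markov property, $P^k_t=Q^k_t+J^k_t$, where
\begin{align*}
Q^k_tf(\xi)&=\E_\xi\left[e^{ik\cdot Z_t}f(Y_t);\ t<T_K\wedge\tau_\d\right],\\
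J^k_tf(\xi)&=\E_\xi\left[e^{ik\cdot Z_{T_K}}P^k_{t-T_K}f(Y_{T_K});\ T_K\leq t\right].
\end{align*}
On $L^\infty(\varphi)$, we have $\|Q^k_t\|\leq e^{-\gamma_1t}$. For $\zeta\in E$, $|f|\leq\varphi$ and $s,s'\leq t$, the Cauchy--Schwarz inequality, (S1) and~\eqref{eq:moments} give
\begin{equation}\label{eq:equicont}
\left|P^k_sf(\zeta)-P^k_{s'}f(\zeta)\right|\leq C_{\zeta,t}\,\P_\zeta(X_s\neq X_{s'})^{1/2}\leq C_{\zeta,t}\,|s-s'|^{1/2}.
\end{equation}
By the Arzel\`a--Ascoli theorem, the map sending $f$ to $(s,\zeta)\mapsto P^k_sf(\zeta)$ is compact from $L^\infty(\varphi)$ to $C([0,t]\times K)$. Hence $J^k_t$ is compact. It follows that $\|P^k_t\|$ is locally bounded in $t$, and that the essential spectral radius of $P^k_1$ is at most $e^{-\gamma_1}$.

Let $\Pi_k$ be the spectral projection of $P^k_1$ corresponding to $\{z:|z|\geq e^{-\gamma}\}$. It has finite rank and commutes with every $P^k_t$, and $\|P^k_t(1-\Pi_k)\|\leq C_ke^{-\gamma t}$. On the range of $\Pi_k$, the finite-dimensional semigroup $P_t^k$ is continuous by~\eqref{eq:equicont}. It is therefore of the form $e^{-tG_k}$, where the eigenvalues of $G_k$ have real parts at most $\gamma$. This proves~\eqref{eq:main}.

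\subsection{The leading eigenvalue}

Assume that $G_kf=zf$ and $f(\xi)\neq0$. By~\eqref{eq:lambda0} and~\eqref{eq:holder}, for all $\lambda<\lambda_0$,
\[
e^{-t\operatorname{Re}z}|f(\xi)|\leq P_t|f|(\xi)=O(e^{-\lambda t}).
\]
So $\operatorname{Re}z\geq\lambda_0$. If $G_0$ had no eigenvalue with real part $\lambda_0$, then~\eqref{eq:main} would give $\P_\xi(t<\tau_\d)\leq C\varphi(\xi)e^{-\lambda t}$ for some $\lambda>\lambda_0$. This contradicts~\eqref{eq:lambda0}.

For each $s>0$, the positive operator $P_s$ thus has spectral radius $e^{-\lambda_0s}$. This number is a pole of its resolvent, and its peripheral spectrum is finite. Now, if the spectral radius $r$ of a positive operator on a Banach lattice is a pole of the resolvent, then its peripheral spectrum is cyclic: if it contains $re^{i\theta}$, it contains $re^{in\theta}$ for all $n$ (see~\cite[Chapter V, Section 4]{Schaefer}). Therefore, if $\lambda_0+i\theta$ is an eigenvalue of $G_0$, then $e^{is\theta}$ is a root of unity for every $s>0$. Hence $\theta=0$, which ends the proof of Theorem~\ref{thm:main}.

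\section{Proof of the other results of Section~\ref{sec:main}}\label{sec:proof-other}

\subsection{Proof of Theorem~\ref{thm:yaglom}}

By Theorem~\ref{thm:main} and the Jordan decomposition of $G_0$, there exist an integer $j\geq0$ and an operator $B\neq0$ such that
\begin{equation}\label{eq:B}
t^{-j}e^{\lambda_0t}P_t\xrightarrow[t\to\infty]{}B
\end{equation}
in operator norm. The convergence is exponentially fast if $j=0$. As a norm limit of nonnegative kernels, $B$ is a nonnegative kernel, and $P_sB=BP_s=e^{-\lambda_0s}B$. The function $\eta=B\one_E$ is nonnegative and not identically zero. It satisfies
\begin{equation}\label{eq:eta}
\eta(\xi)=e^{\lambda_0s}P_s\eta(\xi)\geq e^{\lambda_0s}P_s(\xi,\zeta)\,\eta(\zeta).
\end{equation}
If every state is accessible from $\xi$, then $\eta(\xi)>0$ by~\eqref{eq:eta}. This proves~(i), with $c=\eta(\xi)$ and with the limit $B(\xi,\cdot)/\eta(\xi)$.

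Assume now (I). Its second part gives $\eta(o)>0$. Its first part and~\eqref{eq:eta} then give $\eta>0$ on $E$. Applying~\eqref{eq:B} to $\eta$ shows that $t^{-j}\eta\to B\eta$, and $B\eta$ is positive. So $j=0$ and $B\eta=\eta$.

Consider the Markov semigroup $e^{\lambda_0t}P_t(\xi,\zeta)\eta(\zeta)/\eta(\xi)$. For each $\xi$, the measure $B(\xi,\zeta)\eta(\zeta)/\eta(\xi)$ is an invariant probability for it. There is at most one such probability, since $o$ is accessible from every state. Hence $B(\xi,\zeta)=\eta(\xi)\nu_{QSD}(\zeta)$ for a probability measure $\nu_{QSD}$, which is quasi-stationary and integrates $\varphi$. Thus~\eqref{eq:B} gives~\eqref{eq:expo}, which also shows that $\eta$ and $\nu_{QSD}$ do not depend on $q$. The last inequality of~(ii) follows by integrating~\eqref{eq:expo} with respect to $\pi$ and normalizing.

\subsection{Proof of Proposition~\ref{prop:return}}

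Let $P^\circ f=P_1(\one_{E\setminus\{o\}}f)$, so that $(P^\circ)^n\one_E(\xi)=\P_\xi(n<N_o\wedge\tau_\d)$. This operator is a rank one perturbation of $P_1$. Its essential spectral radius is therefore smaller than $e^{-\lambda_0}$. It is enough to show that it has no eigenvalue $z$ with $|z|\geq e^{-\lambda_0}$.

Assume that $P^\circ f=zf$ for such a $z$. Then
\[
e^{-\lambda_0}\nu_{QSD}(|f|)\leq\nu_{QSD}(P^\circ|f|)=e^{-\lambda_0}\big(\nu_{QSD}(|f|)-\nu_{QSD}(o)|f(o)|\big).
\]
So $f(o)=0$ and $P_1f=zf$. By~\eqref{eq:B}, $(ze^{\lambda_0})^nf\to\nu_{QSD}(f)\,\eta$. Evaluating at $o$ gives $\nu_{QSD}(f)=0$, and hence $f=0$. This proves the tail bound.

In particular, $F(s)=\E_o[s^{N_o};N_o<\infty]$ is analytic for $|s|<e^{\lambda_0+\delta}$. By~\eqref{eq:expo}, the series $\sum_ns^n\P_o(Y_n=o)=1/(1-F(s))$ converges for $0\leq s<e^{\lambda_0}$ and diverges at $e^{\lambda_0}$. So $F(e^{\lambda_0})=1$.

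\subsection{Proof of Theorem~\ref{thm:band}}

Write $t=n+u$ with $n$ an integer and $u\in[0,1)$. We define
\begin{align*}
F_\xi(s,k)&=\E_\xi\left[s^{N_o}e^{ik\cdot Z_{N_o}};\,N_o<\infty\right],\\
I_\xi(s,k)&=\sum_{n\geq0}s^n\,\E_\xi\left[e^{ik\cdot Z_{n+u}}g(Y_{n+u});\ n<N_o,\ n+u<\tau_\d\right].
\end{align*}
We have $\|Z_t\|\leq\diam\xi+R_t$. By Proposition~\ref{prop:return}, \eqref{eq:moments} and H\"older's inequality, there exists $\delta_1>0$ such that both functions are analytic and bounded for $|s|<e^{\lambda_0+\delta_1}$ and $k$ in a complex neighborhood of $\R^d$. The bounds are uniform in $u$ and $g$. Decomposing at the successive integer times at which $Y=o$, we obtain
\begin{equation}\label{eq:renewal}
\sum_{n\geq0}s^nP^k_{n+u}g(\xi)=I_\xi(s,k)+\frac{F_\xi(s,k)\,I_o(s,k)}{1-F_o(s,k)}.
\end{equation}

By assumption, $\P_o(N_o=1,Z_1=x)>0$ for all $x\in\Z^d$. Since $F_o(e^{\lambda_0},0)=1$, the only zero of $1-F_o$ in $\{|s|\leq e^{\lambda_0}\}\times[-\pi,\pi]^d$ is $(e^{\lambda_0},0)$, and $\partial_sF_o>0$ there. By Rouch\'e's theorem and the implicit function theorem, there exist $\delta_2\in(0,\delta_1)$ and a small open ball $U$ with the following property. For $k\in\overline U$, the function $1-F_o(\cdot,k)$ has exactly one zero $e^{\lambda(k)}$ in $\{|s|\leq e^{\lambda_0+\delta_2}\}$. This zero is simple, lies in the interior of the disc and is analytic in $k$. By compactness, there exists $\delta\in(0,\delta_2]$ such that, for $k\in[-\pi,\pi]^d\setminus U$, there is no zero in $\{|s|\leq e^{\lambda_0+\delta}\}$.

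Cauchy's formula applied to~\eqref{eq:renewal} now gives~\eqref{eq:band}, with
\[
\alpha(n+u,k)=e^{\lambda(k)u}\,\frac{F_\xi\,I_o}{s\,\partial_sF_o}\bigg|_{s=e^{\lambda(k)}}.
\]
This function is Lipschitz in $k$, uniformly in $u$ and $g$. Comparing with~\eqref{eq:expo} shows that $\alpha(t,0)=\eta(\xi)\nu_{QSD}(g)$.

Finally, let $\widetilde\E$ be the expectation for the probability $e^{\lambda_0N_o}\one_{N_o<\infty}\P_o$. Then $\widetilde\E\exp\big((\lambda(k)-\lambda_0)N_o+ik\cdot Z_{N_o}\big)=1$. Differentiating twice at $k=0$ gives the expansion of $\lambda$, with
\[
v=\frac{\widetilde\E Z_{N_o}}{\widetilde\E N_o}\qquad\text{and}\qquad k\cdot\Gamma k=\frac{\widetilde\E\left[\big(k\cdot(Z_{N_o}-vN_o)\big)^2\right]}{\widetilde\E N_o}.
\]
The matrix $\Gamma$ is positive definite, because $(N_o,Z_{N_o})$ takes every value $(1,x)$ with positive probability. The lower bound on $\operatorname{Re}\lambda(k)$ follows if $U$ was chosen small enough.

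\section{Proof of Theorem~\ref{thm:analytic}}\label{sec:proof-analytic}

Fix rates $w^0$ for which the system is exponentially ergodic, and start the backward process from $o$. Unless otherwise stated, probabilities refer to these rates.

\begin{lem}\label{lem:volume}
The random variable $\int_0^{\tau_\d}|X_s|\,ds$ has a finite exponential moment.
\end{lem}

\begin{proof}
Let $T$ be large and $L=\lceil(2\kappa+1)T\rceil\geq2\rho$. For $j\in\Z^d$, let $\Lambda_j=Lj+[0,L)^d$. We say that the block $(j,n)\in\Z^d\times\Z_+$ is \emph{visited} if $\supp X_s$ meets $\Lambda_j$ for some $s\in[nT,(n+1)T]$. New sites appear within distance $2\rho$ of the support. So the visited blocks form a set which contains $(0,0)$ and is connected for the $\ell^\infty$ adjacency.

We say that $(j,n)$ is \emph{bad} if, for some $x$ within distance $L$ of $\Lambda_j$,
\[
\cL\big(x,L,[-(n+1)T,-(n-1)T]\big)\text{ occurs}\quad\text{or}\quad H_{(n-1)T,nT}(x)\neq\emptyset.
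\]
This has probability at most $p_T=CL^d(e^{-T}+\Delta(T))$, which tends to $0$ when $T\to\infty$. By~\eqref{eq:local}, it only depends on the Poisson points in this time interval whose windows are within distance $3L$ of $\Lambda_j$.

Every visited block $(j,n)$ with $n\geq1$ is bad. Indeed, let $y\in\Lambda_j\cap\supp X_s$, with $s\in[nT,(n+1)T]$. By~\eqref{eq:additive}, $y\in H_{(n-1)T,s}(x)$ for some $x$, and then $H_{(n-1)T,nT}(x)\neq\emptyset$. Either $\|x-y\|\leq L$, or a chain links $y$ to a site outside $\Lambda(y,L)$. In both cases the block is bad. Similarly, a visited block $(j,0)$ with $\|j\|\geq2$ is bad, since it contains a site $y$ with $\|y\|>L$ which is linked to $0$ by a chain.

There are at most $C_d^N$ connected sets of $N$ blocks containing $(0,0)$. Any set of $N$ blocks contains $N/C_d$ blocks whose bad events are independent, where $C_d$ only depends on $d$. So, for $N>3^d$, the probability that at least $N$ blocks are visited is at most $C_d^Np_T^{(N-3^d)/C_d}$. For $T$ large, this decays exponentially in $N$. Each visited block contributes at most $L^dT$ to the integral.
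\end{proof}

Call a Poisson point at time $-s$ \emph{active} if its window meets $\supp X_{s-}$. The process $X$ is a function of the active points. Let $\mathcal N_\psi(t)$ be the number of active points of type $\psi$ with $s\leq t$, and let
\[
V(t)=\int_0^t\#\{x:(x+W)\cap\supp X_s\neq\emptyset\}\,ds .
\]
By Lemma~\ref{lem:volume}, $V(\infty)$ has a finite exponential moment. So does $\mathcal N_\psi(\infty)$, by the Cauchy--Schwarz inequality, since $\exp(\theta\mathcal N_\psi(t)-(e^\theta-1)w^0_\psi V(t))$ is a supermartingale.

For $w\in\mathbb C^\Psi$, define
\[
\mathcal D_n(w)=\prod_{\psi\in\Psi}\left(\frac{w_\psi}{w^0_\psi}\right)^{\mathcal N_\psi(n)}e^{-(w_\psi-w^0_\psi)V(n)}.
\]
For positive rates $w$, this is the density of the law of the active points up to time $n$ under $w$, with respect to their law under $w^0$. For any $p\geq1$, the previous exponential moments show that $\sup_n|\mathcal D_n(w)|$ is bounded in $L^p$, uniformly for $w$ in a small enough complex neighborhood of $w^0$.

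For real $w$ close to $w^0$, the Cauchy--Schwarz inequality gives
\[
\Delta^w(n)=\E_o[\mathcal D_n(w);n<\tau_\d]\leq Ce^{-cn}.
\]
Since $\Delta^w$ is non-increasing, exponential ergodicity is an open condition.

Next, by Proposition~\ref{prop:return} and H\"older's inequality with $p$ large, the series
\[
F(s,w)=\sum_{n\geq1}s^n\,\E_o[\mathcal D_n(w);N_o=n]
\]
converges uniformly in a complex neighborhood of $(e^{\lambda_0(w^0)},w^0)$. It is thus holomorphic there. At this point, $F=1$ and $\partial_sF>0$. The implicit function theorem provides an analytic solution $s(w)$ of $F(s,w)=1$, which is positive for real $w$.

For real $w$, the function $F(\cdot,w)$ is the generating function of $N_o$ under the rates $w$. It is strictly increasing where it is finite, and it equals $1$ at $e^{\lambda_0(w)}$ by Proposition~\ref{prop:return}. Hence $\lambda_0(w)=\log s(w)$, and Theorem~\ref{thm:analytic} is proved.

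\begin{rem}
The resets were only used to make $o$ accessible. For the contact process, we may restrict $\cE$ to the functions $\max_{x\in A}\omega(x)$, from which $o$ is accessible through deaths. The same proof then shows that the decay rate is analytic in the whole subcritical phase. Its continuous differentiability was proved in~\cite{SS}.
\end{rem}

\end{document}
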